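# Critical percolation: an exponential form of the Hongler–Smirnov theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a real function $\phi$ on the boundary of a domain we attach an observable of critical site percolation on the triangular lattice, built from a product over the interfaces joining two boundary points. We prove that, once normalized, it converges to $e^h$, where $h$ is holomorphic with imaginary part $\phi$ on the boundary. The theorem of Hongler and Smirnov on the expected number of crossing clusters is the first-order term for a two-valued $\phi$. In the half-plane we also compute the normalization, which is exactly Gaussian in $\phi$. Neither SLE nor Cardy's formula is used.

## 1. Introduction

Smirnov's proof [14] of Cardy's formula [4] rests on a percolation observable with a holomorphic scaling limit. Hongler and Smirnov [8] found a second one, which yields the expected number of crossing clusters, and asked whether others can be computed without SLE.

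We show that their observable is the linearization of a nonlinear family indexed by functions $\phi$ on the boundary, and we find the limit of this family in every Jordan domain (Theorem 1). In the half-plane no normalization is needed (Theorem 2). For example, for smooth compactly supported $\phi$,

$$\mathbb E\prod_{a<b}\frac{\cos(\frac\pi6+\phi(b)-\phi(a))}{\cos\frac\pi6}\ \longrightarrow\ \exp\Big(-\frac3{4\pi^2}\iint\frac{(\phi(x)-\phi(y))^2}{(x-y)^2}\,dx\,dy\Big),$$

where the product runs over the interfaces with ends $a<b$ on the real line. This identity has the form of the strong Szegő theorem.

The configurations with a disorder and their grouping in triples are due to Khristoforov and Smirnov [12]; see also [11]. Cosine weights go back to Baxter, Kelland and Wu [2], and a Gaussian formula for loops of the full-plane random-cluster model on $\mathbb Z^2$ is proved by other methods in [7]. Boundary weights compatible with discrete holomorphicity are studied in [6]. Jiang and Yao [9] used SLE to compute the renewal law of the interfaces nested around one boundary point. Recovering a partition function from an observable through a logarithmic derivative is familiar from the Ising model [5], and our coupling lemma is in the spirit of Kesten [10].

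## 2. Notation and Setup

### 2.1 Graph and Model

Let $\Omega$ be a Jordan domain. Let $\Omega_\delta$ be Jordan domains made of regular hexagons of width $\delta$, whose boundaries converge to $\partial\Omega$ uniformly up to parametrization. The hexagons are independently black or white with probability $1/2$.

An *edge* is always one shared by two hexagons of $\Omega_\delta$, and a *terminal* is an end of an edge lying on $\partial\Omega_\delta$. The *configuration* is the set of edges separating the two colours. It is uniform among the sets with even degree at all interior vertices. It consists of disjoint loops and *chords*, which are simple paths joining two terminals.

Let $z$ be the midpoint of an edge, and $\pi$ a path of half-edges from $z$ to a terminal. The symmetric difference of the configuration with $\pi$ is a *twisted configuration*. Its law $\mathbb P_z$ does not depend on $\pi$. It consists of loops, chords, and one *line* from $z$ to a terminal $b_*$.

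We use the same definitions in the upper half-plane $\mathbb H$, discretized by horizontal rows of hexagons with terminals at $\delta\mathbb Z$. There all interfaces are almost surely finite.

### 2.2 Observables

Put
$$t(x)=\cos x-\frac{\sin x}{\sqrt3}=\frac{\cos(x+\pi/6)}{\cos(\pi/6)}.$$
Let $\phi$ be a function on the boundary. A chord $\gamma$ cuts off from $z$ a boundary arc, running counterclockwise from $a$ to $b$. Set $D_\gamma=\phi(b)-\phi(a)$ and
$$W_z=\prod_\gamma t(D_\gamma),\qquad \Phi^\phi_\delta(z)=\mathbb E_z\big[e^{i\phi(b_*)}W_z\big].$$
If $z$ is a boundary point other than a terminal, the same product makes sense for the ordinary configuration, and we put $Z^\phi_\delta(z)=\mathbb E[W_z]$. In $\mathbb H$ we allow $z=\infty$. Points of $\bar\Omega$ are replaced by nearest admissible lattice points, and indices are dropped when clear.

We call a real $\phi$ *small* if $\sup|\phi|<\pi/6$. All weights are then bounded above and away from zero.

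## 3. Conformal invariance and main results

### 3.1 Limit of the observables

Let $\phi$ be a small step function on $\partial\Omega$ with jumps at $x_1,\dots,x_m$, and let $w$ be another boundary point. Let $h$ be the holomorphic function whose imaginary part is the bounded harmonic extension of $\phi$, with $\operatorname{Re}h(w)=0$. For $0<\theta\le1$ put
$$H^\theta_\delta(z)=\frac1\theta\log\frac{\Phi^{\theta\phi}_\delta(z)}{|\Phi^{\theta\phi}_\delta(w)|},$$
and define $H_\delta^0$ by continuity.

**Theorem 1.** *As $\delta\to0$, $H^\theta_\delta\to h$ uniformly in $\theta\in[0,1]$ and on compact subsets of $\bar\Omega\setminus\{x_1,\dots,x_m\}$. At boundary points other than the jumps, $Z^\phi_\delta(z)/Z^\phi_\delta(w)\to e^{\operatorname{Re}h(z)}$.*

We recall the setting of [8]. Two points $l,r$ split the boundary into the counterclockwise arcs $u$, from $r$ to $l$, and $d$, from $l$ to $r$, with $w\in u$.

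- $H^l_\delta(z)$ and $H^r_\delta(z)$ are the expected signed numbers of simple left, respectively right, boundaries of white clusters joining $u$ to $d$ that pass between $w$ and $z$.
- $H^u_\delta(z)$ is the probability that a white simple path from $d$ to $d$ surrounds $z$ and is connected to $u$. The function $H^d_\delta$ is defined symmetrically.

We identify a path of hexagons with the curve through their centres. The main theorem of [8] says that $H_\delta=H^l_\delta+H^r_\delta-\frac{\sqrt3}2i(H^u_\delta-H^d_\delta)$ converges to the conformal map onto the strip $|\operatorname{Im}|<\sqrt3/4$, normalized as above.

**Corollary 1.** *For $\phi=\sqrt3/4$ on $u$ and $\phi=-\sqrt3/4$ on $d$, we have $H^0_\delta=H_\delta+o(1)$. Thus the theorem of [8] is the case $\theta=0$ of Theorem 1. Moreover, $2H^u_\delta$ and $2H^d_\delta$ converge separately, to the harmonic measures of $d$ and $u$.*

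*Proof.* Let $n_L$ and $n_R$ count the chords from $u$ to $d$ on the left and on the right of $z$. Differentiating in $\theta$ gives
$$H^0_\delta(z)=\tfrac12\mathbb E_z[n_L-n_R]-\tfrac12\mathbb E_w[n_L-n_R]+\tfrac{\sqrt3}4i\big(\mathbb P_z(b_*\in u)-\mathbb P_z(b_*\in d)\big).$$
Passing between vertices and midpoints matters only if a macroscopic chord comes within $O(\delta)$ of $z$ or $w$. This costs $o(1)$.

Call a chord $\gamma$ *visible* if some path $\pi$ from $z$ to a terminal avoids it. Chords of twisted configurations are visible. Flipping $\pi$ shows that a visible chord has the same probability under $\mathbb P$ and $\mathbb P_z$.

Erasing the loops of the hexagons along each side of a chord from $u$ to $d$ gives two simple paths. The chord is visible exactly when $z$ is not between them. One of the two paths, each with probability $1/2$, is white, and these white paths are the boundaries counted in [8]. So the real parts agree.

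Next let $\Gamma$ be the family of chords with an end on $u$. Flipping a path chosen as a function of $\Gamma$ shows that $\mathbb P_z(b_*\in d)$ is the $\mathbb P$-probability that $z$ can be joined to a terminal of $d$ avoiding $\Gamma$. This happens if a monochromatic simple path from $d$ to $d$ surrounds $z$.

Conversely, suppose it happens. Take the triangles dual to the interior vertices reachable from $z$ avoiding $\Gamma$. Their union is a disc, because the chords of $\Gamma$ are attached to $u$. The part of its boundary not along $d$ crosses no interface. It is therefore a monochromatic simple path from $d$ to $d$ around $z$, connected to $u$ in its own colour.

Only one colour can have such a path, so $\mathbb P_z(b_*\in d)=2H^u_\delta(z)+o(1)$. The same holds with $u$ and $d$ exchanged. These two probabilities add up to one, which gives the last claim. ∎

### 3.2 Formulae

Let $f:\Omega\to\mathbb H$ be conformal and finite at the points considered, and let $s_j$ be the counterclockwise jump of $\phi$ at $x_j$. For boundary points, Theorem 1 reads
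$$\frac{Z_\delta(z)}{Z_\delta(w)}\longrightarrow\prod_j\Big|\frac{f(w)-f(x_j)}{f(z)-f(x_j)}\Big|^{s_j/\pi}.$$
With two arcs, $Z_\delta(z)$ is the exponential moment $\mathbb E[t(-s)^{n_L}t(s)^{n_R}]$, for any $|s|<\pi/3$.

For real $\phi,f\in C^2_c(\mathbb R)$, put
$$\mathcal S\phi(z)=\frac1\pi\int\frac{\phi(x)}{x-z}\,dx,\qquad \mathcal E(f,\phi)=\iint\log|x-y|\,f'(x)\phi'(y)\,dx\,dy .$$
On $\mathbb R$ we have $\mathcal S\phi=\mathcal H\phi+i\phi$, where $\mathcal H\phi(z)=-\frac1\pi\int\log|x-z|\,\phi'(x)\,dx$.

**Theorem 2.** *In the half-plane, for every real $\phi\in C^2_c(\mathbb R)$, small or not,*
$$Z^\phi_\delta(\infty)\to\exp\Big(\frac3{2\pi^2}\mathcal E(\phi,\phi)\Big),\qquad \Phi^\phi_\delta(z)\to\exp\Big(\frac3{2\pi^2}\mathcal E(\phi,\phi)+\mathcal S\phi(z)\Big),$$
*the latter locally uniformly on $\bar{\mathbb H}$.*

The first limit is the formula in the introduction.

### 3.3 Open questions

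We determine the normalization only in the half-plane and only for smooth $\phi$. For step functions $\phi,\phi'$ in a Jordan domain, with jumps $s_i$ at $x_i$ and $s'_j$ at different points $x_j'$, we expect but do not prove that
$$\frac{Z^{\phi+\phi'}_\delta}{Z^\phi_\delta Z^{\phi'}_\delta}\to\prod_{i,j}|f(x_i)-f(x'_j)|^{3s_is'_j/\pi^2}.$$
We also leave open the case of step functions that are not small, where weights can be negative.

## 4. Outline of the proof

Sections 5–7 show that the normalized observables are precompact, that their limits have argument $\phi$ on the boundary, and that these limits are holomorphic. This determines them up to a positive factor and proves Theorem 1.

Section 8 finds that factor in the half-plane. We perturb $\phi$ by a narrow bump and place $z$ at its centre, which is allowed because the dependence on $z$ is now known. The response to the bump turns out to be a constant times $\partial_zZ$. This gives a differential equation for $Z(\infty)$, and the identity $t(-\pi/3)=1$ fixes the constant.

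## 5. Precompactness

Below $C,c,\alpha$ are positive constants, independent of $\delta$, that may change from line to line. We use the RSW and BK inequalities [3] and the universal half-plane bounds [13, Theorem 24]. The latter say that, for $\delta\le\rho\le R$, a half-annulus of radii $\rho$ and $R$ is crossed

- by an interface with probability at most $C\rho/R$ (the *two-arm bound*);
- by two disjoint pieces of interface with probability at most $C(\rho/R)^2$ (the *three-arm bound*).

Our first lemma is a weak form of an estimate of Aizenman [1].

**Lemma 1.** *Colour any set of hexagons independently. Let $X$ be the largest size of a family of connected monochromatic sets, each of diameter at least $\ell$ and meeting a given ball of radius $M\ell$, with no hexagon in more than six of them. Then $\mathbb Ee^{\lambda X}\le C(\lambda,M)$ for all $\lambda$.*

*Proof.* Tile the $\ell$-neighbourhood of the ball by squares $Q$ of side $\ell/k$. We may assume $\ell/k\gg\delta$, since otherwise $X$ is bounded. Let $X_Q$ be the largest number of disjoint monochromatic crossings of $3Q\setminus Q$. By RSW and BK these variables have exponential tails with an absolute rate. They are finitely dependent, so $\mathbb E\exp(c\sum X_Q)\le C(k,M)$ with $c$ absolute.

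By Menger's theorem at most $6X_Q$ sets of the family cross $3Q\setminus Q$. Each set crosses at least $k/4$ of these annuli. Hence $X\le24k^{-1}\sum X_Q$, and we take $k$ large. ∎

The hexagons along one side of an interface form such a set, so Lemma 1 bounds numbers of interfaces. Twisted configurations reduce to ordinary ones in two ways.

- **(T1)** In a ball away from $z$ they are ordinary, since $\pi$ can be chosen outside the ball.
- **(T2)** Given the line, the rest is the configuration of a colouring in which the hexagons touching the line are white and the others are independent. Every chord has a black side, so RSW and Lemma 1 apply to the chords.

**Lemma 2.** *Let $\pi$ be a lattice path in $\bar\Omega_\delta$ from $z$ to $z'$, of diameter at most $\rho\ge\delta$. Flipping its interior half-edges maps $\mathbb P_z$ to $\mathbb P_{z'}$. Chords avoiding $\pi$ are common to the two configurations and do not separate $z$ from $z'$. Outside an event of probability $C(\rho/R)^\alpha$, all other chords have diameter at most $R$, and the two lines end at the same terminal or both end within $R+\rho$ of $z$.*

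*Proof.* The bound on diameters follows from (T2). Suppose one line ends at a terminal farther than $R+\rho$ from $z$. That terminal is occupied in the other configuration too. A chord ending there would avoid $\pi$ and so be common to both, which is impossible. Hence the other line ends there. ∎

### 5.1 Step functions

Fix a compact set $K\subset\bar\Omega\setminus\{x_j\}$ containing $w$, and tiny balls $B_j$ centred at the $x_j$. Starting from $x_j$, examine the terminals in counterclockwise order, and at each one follow the interface starting there, if any. Stop as soon as the boundary or the current interface leaves $B_j$.

Let $\mathcal F$ be the information so obtained for all $j$, and $W^\circ$ the product of the weights of the completely revealed chords. Their joint law is the same under $\mathbb P$ and under all $\mathbb P_z$ with $z\in K$, because $\pi$ can avoid the balls. By the same proof, Lemma 2 holds conditionally on $\mathcal F$ when $R$ is small. Let $N$ be the number of remaining chords with $D_\gamma\ne0$.

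**Lemma 3.** *For $z\in K$ and all $\lambda$, $\mathbb E_z[e^{\lambda N}\mid\mathcal F]\le C(\lambda)$. The same holds under $\mathbb P$.*

*Proof.* Discard the at most $m$ partially revealed chords. Any other chord counted by $N$ has its ends on different arcs. If it lies in no $3B_j$, it has a piece of diameter at least $c$ outside all the $2B_j$.

If it lies in $3B_j$, it surrounds $x_j$ and starts from a terminal that was not examined. It then encloses everything revealed at $x_j$. So its diameter is at least $c$, and the hexagons on its outer side are unrevealed.

In both cases the chord is bordered by unrevealed hexagons along a piece of diameter at least $c$, which we can shorten so that it stays away from $z$. Cover $\bar\Omega$ by finitely many small balls, and apply (T1), Lemma 1 and Hölder's inequality. ∎

**Proposition 1.** *Let $m_\theta=\mathbb EW^\circ$, computed for $\theta\phi$. The functions $\Psi=(\Phi^{\theta\phi}_\delta/m_\theta-1)/\theta$ are bounded and asymptotically equicontinuous on $K$, uniformly in $\theta\in(0,1]$. Moreover $|\Phi_\delta^{\theta\phi}|\ge cm_\theta$ on $K$.*

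*Proof.* The ratio $\Phi/m_\theta$ is the mean of $V=e^{i\theta\phi(b_*)}W_z/W^\circ$ under the measure tilted by $W^\circ/m_\theta$. The tilt is $\mathcal F$-measurable, so Lemmas 2 and 3 remain valid under it.

We have $|\log V|\le C\theta(N+1)$ and $|\arg V|<\pi/6$. This gives the upper bound and, by Jensen's inequality, the lower bound.

Nearby points of $\Omega_\delta$ are joined by paths of small diameter $\rho$. Fix $R$ so small that $\phi$ is constant within $2R$ of any point of $K$. Outside the exceptional event of Lemma 2, $V$ is unchanged. By Cauchy–Schwarz, $|\Psi(z)-\Psi(z')|\le C\rho^\alpha$. ∎

### 5.2 The half-plane

Write $W^*=\sup|W_z|$, the supremum being over boundary points $z$.

**Lemma 4.** *Let $\phi$ be supported in $[-L,L]$. The following bounds hold for every $p$. They are uniform in $\delta$ and $z$, and over bounded sets of $\phi$ in $C^1$ (with $\sup|\phi|$ bounded away from $\pi/6$ in (ii) and (iii)).*

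*(i) Even for complex $\phi$, the variable $W^*$ under $\mathbb P$ and the variable $W_z$ under $\mathbb P_z$ are bounded in $L^p$.*

*(ii) For small $\phi$, all exponential moments of $|\log W_z|$ are bounded. Any translation-invariant class of chords of diameter at most $\rho$ contributes $O(\sqrt\rho)$ in $L^p$ to $\log W_z$. For boundary points this holds with the supremum over $z$ inside the norm.*

*(iii) For small $\phi$ and $x$ on the boundary, $\|\sup_{|z-x|\le\rho}|W_z-W_x|\|_p\le C\rho^\alpha$, where $z$ ranges over the boundary. Resampling the colours in $B(x,\rho)$ changes $W_x$ by $O(\rho^\alpha)$ in $L^p$.*

*Proof.* Let $\ell\le1$ be dyadic and $I$ a dyadic interval of length $\ell$. Let $X_I$ count the chords with left end in $I$ and diameter in $(\ell/2,\ell]$. Only $O(1/\ell)$ intervals matter. The $X_I$ are finitely dependent and have all exponential moments bounded, by Lemma 1. The number $X_\infty$ of chords of diameter greater than $1$ with an end in $[-L,L]$ also has all exponential moments bounded.

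Let $T_\ell=\sum(\phi(b)-\phi(a))$, summed over the chords $a<b$ of scale $\ell$, or over those in the given class. It is centred, by translation invariance. It is also a sum of $O(1/\ell)$ finitely dependent terms, each bounded by $C\ell X_I$. Hence
$$R_\ell=|T_\ell|+\ell^2\sum_IX_I+\ell\max_IX_I\quad\text{satisfies}\quad\mathbb E\,e^{\lambda R_\ell/\sqrt\ell}\le C(\lambda).$$
By convexity, $\rho^{-1/2}\sum_{\ell\le\rho}R_\ell$ obeys the same bound.

Now $\log t(D)=-D/\sqrt3+O(|D|^2)$. For complex $D$ we use this only as an upper bound on $|t(D)|$. Moving $z$ from $\infty$ reverses only chords from $O(1)$ intervals at each scale. So scale $\ell$ contributes at most $CR_\ell$ to $\log|W_z|$, and the larger chords at most $CX_\infty$. For twisted configurations take $\pi$ vertical. Again only $O(1)$ intervals per scale are affected, and (T2) bounds their counts. This proves (i) and (ii).

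Outside an event of probability $C\rho^\alpha$, no chord of diameter greater than $\sqrt\rho$ meets $B(x,2\rho)$. So (iii) follows from (i) and (ii). ∎

For small $\phi$, Lemma 4 and Lemma 2 with $R=\sqrt\rho$ show that $\Phi_\delta$ is bounded, bounded away from zero, and asymptotically equicontinuous.

Moreover $\Phi_\delta(z)-Z_\delta(\infty)\to0$ as $z\to\infty$, uniformly in $\delta$. Indeed, take $\pi$ outside $B(0,|z|/2)$. Then $e^{i\phi(b_*)}W_z=W_\infty$ unless an interface joins $[-L,L]$ to the boundary of that ball.

## 6. Boundary conditions

**Lemma 5.** *Let $b$ be a terminal, $z$ the midpoint of its edge, and $z'$ a boundary point next to $b$. For a step function and $z\in K$,*
$$\Phi_\delta^{\theta\phi}(z)=e^{i\theta\phi(b)}Z_\delta^{\theta\phi}(z')+o(\theta m_\theta).$$
*In the half-plane, for small $\phi$, the same holds with $\theta=1$ and error $o(1)$.*

*Proof.* Flipping the half-edge $zb$ turns the twisted configuration into an ordinary one. Either the line was this half-edge, or it becomes the chord ending at $b$. That chord has diameter at most $\sqrt\delta$ except with probability $C\delta^\alpha$, also conditionally on $\mathcal F$. All other chords keep their weights. Conclude by Cauchy–Schwarz with Lemma 3 or Lemma 4. ∎

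## 7. Analyticity

### 7.1 Discrete Cauchy–Riemann equations

**Proposition 2.** *Let $z_1,z_2,z_3$ be the midpoints around an interior vertex $v$, in counterclockwise order, and let $\tau=e^{2\pi i/3}$. For every $\phi$,*
$$\sum_{k=1}^3\tau^k\,\Phi^\phi_\delta(z_k)=0.$$

*Proof.* As in [12], group the configurations twisted at $z_1,z_2,z_3$ into triples that become one and the same set when the half-edge $vz_k$ of the $k$-th is flipped. In this set, either one or three strands leave $v$.

If there is one strand, or if two of the three form a loop, the three configurations have the same chords and the same $b_*$. Their contribution vanishes because $\sum\tau^k=0$.

Otherwise the strands end at terminals $b_1,b_2,b_3$, in counterclockwise order. In the $k$-th configuration the line ends at $b_k$, and a chord through $v$ cuts off the arc from $b_{k+1}$ to $b_{k+2}$. The remaining chords are common. Put $y_k=\phi(b_k)+2\pi k/3$. Since $t(x)=\frac2{\sqrt3}\sin(x+2\pi/3)$, the contribution is a multiple of
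$$\sum_ke^{iy_k}\sin(y_{k+2}-y_{k+1}).$$
This is zero, being the linear relation among three vectors in the plane. ∎

### 7.2 Morera's condition

Proposition 2 says that the midpoint Riemann sum for $\oint\Phi_\delta\,dz$ vanishes around each face of the dual lattice. It therefore vanishes around every dual triangle, and the same is true of $\Psi$. By Morera's theorem, all locally uniform limits are holomorphic.

*Proof of Theorem 1.* Let $\delta\to0$ and $\theta\to\theta_0\in[0,1]$ along any sequence, with $\theta>0$. We have
$$H^\theta_\delta(z)=\theta^{-1}\log(1+\theta\Psi(z))-\theta^{-1}\log|1+\theta\Psi(w)|.$$
By Proposition 1 and a diagonal argument over $K$, a subsequence converges uniformly on compact subsets of $\bar\Omega\setminus\{x_j\}$. This includes the case $\theta_0=0$, where the limit is that of $\Psi-\operatorname{Re}\Psi(w)$.

The limit is holomorphic and its real part vanishes at $w$. Its imaginary part is bounded by $\sup|\phi|$, and equals $\phi$ on the boundary by Lemma 5. So it is $h$. Continuity in $\theta$ covers $\theta=0$, and Lemma 5 gives the statement about $Z_\delta$. ∎

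**Proposition 3.** *In the half-plane, for real $\phi\in C_c^2$, locally uniformly in $z$,*
$$\Phi_\delta(z)=Z_\delta(\infty)e^{\mathcal S\phi(z)}+o(1),\qquad Z_\delta(z)=Z_\delta(\infty)e^{\mathcal H\phi(z)}+o(1).$$
*These relations may be differentiated in $\phi$.*

*Proof.* For small $\phi$ and any subsequential limit $\Phi$, the function $\log\Phi-\mathcal S\phi$ is holomorphic, with bounded imaginary part vanishing on $\mathbb R$. It is thus constant, and its value is read off at infinity. Lemma 5 gives the second relation.

By Lemma 4(i), all these quantities are analytic in $\phi$ and uniformly bounded on bounded sets of $C^1$ with fixed support. Vitali's theorem extends the relations to all $\phi$ and allows differentiation. ∎

## 8. The normalization

From now on we work in the half-plane. The *height* of a chord is its largest imaginary part.

### 8.1 Forgetting the past

We take heights among those of midpoints of vertical edges, and ignore rounding. Fix $q<1/100$. A *state at height $y$* consists of a number $Y\ge y/q$, a set of revealed hexagons with their colours, and a piece of interface $\eta$ between revealed hexagons. We require that

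- $\eta$ starts at height $Y$, stays below it, and is stopped on first reaching height $y$;
- every revealed hexagon below height $y/q$ borders $\eta$.

Colour the other hexagons at random and continue $\eta$. If it ends at a terminal $b$ before returning to height $Y$, let $\Pi$ be the configuration within distance $\rho$ of $b$, translated by $-b$. Otherwise put $\Pi=\dagger$.

**Lemma 6.** *For each $\kappa>0$ there are $q$ and $k$ such that, if $\delta\le\rho\le q^ky$, the laws of $\Pi$ for any two states at height $y$ are within $\kappa$ in total variation.*

*Proof.* Take the unrevealed colours from a fresh colouring of the whole half-plane. Let $V$ be the vertical segment from the tip of $\eta$ to $\mathbb R$. Then $\eta\cup V$ cuts the strip $\{0<\operatorname{Im}<Y\}$ into a western and an eastern part. After flipping colours if necessary, the revealed hexagons below height $y/q$ are white in the west and black in the east.

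Suppose the fresh colouring has a white and a black half-circuit around $V$, both below height $y/q$. The continuation cannot cross the white one in the west, nor the black one in the east, and it changes sides only across $V$. So it stays inside them. By RSW:

$(*)$ *Except with probability $Cq^\alpha$, the continuation stays within distance $y/(8q)$ of the foot of $V$.*

Now translate two states so that both tips are at $iy$, and use the same fresh colouring for both. In this colouring, explore the interface $\zeta$ from $0$, with auxiliary white hexagons along $\mathbb R_-$ and black ones along $\mathbb R_+$. Stop when it reaches height $y/2$, at a point $p$. For a large absolute constant $M$, we have $|p|\le My$ with probability at least $1/2$.

Let $V'$ be the segment from $iy$ to $p$. For either state, $\eta\cup V'\cup\zeta$ cuts the strip in two, with the same rule for revealed colours as before. Give auxiliary independent colours to the hexagons revealed by $\zeta$. With conditional probability at least $c$, independent of $q$, there are a white and a black circuit around $V'$ within distance $y/4$ of it.

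On this event each continuation is confined by the circuits until it meets $\zeta$, which it can do only at $p$. So both reach $p$ while staying above height $y/4$, and then follow $\zeta$ backwards.

Stop both continuations at height $qy$. Except with probability $Cq^\alpha$ this gives two states at that height, and with probability at least $c$ they coincide below height $y/4$. In that case, by $(*)$, their laws of $\Pi$ are within $Cq^\alpha$. The largest total variation distance $d(y)$ thus satisfies
$$d(y)\le(1-c)\,d(qy)+Cq^\alpha .$$
Iterating gives $d(y)\le(1-c)^k+Cq^\alpha/c$. ∎

### 8.2 A local statistic

Let $\phi\in C_c^2$ be small, and let $\Lambda=\delta(\mathbb Z+\frac12)$. For a terminal $b$, put $b^\pm=b\pm\delta/2$ and $\Delta F_b=F_{b^+}-F_{b^-}$. If no chord ends at $b$, then $\Delta W_b=0$. If a chord $\gamma_b$ joins $b$ to $b'$, then
$$\Delta W_b=\frac2{\sqrt3}\,W_{b^-}\frac{\sin D}{t(D)},\quad D=\phi(b')-\phi(b),\qquad\text{and}\qquad\Delta W_{b'}=-\Delta W_b.\tag{1}$$
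The second identity holds because chords do not cross.

Fix a smooth even function $\psi$, nonincreasing on $\mathbb R_+$, equal to $1$ on $[0,\frac12]$ and to $0$ beyond $1$. For $z\in\Lambda$ and $\varepsilon\gg\delta$, put $\psi_z=\psi((\cdot-z)/\varepsilon)$. On terminals,
$$\psi_z=\sum_{s\in\delta\mathbb N}\mu(s)\mathbf 1_{(z-s,z+s)},$$
where $\mu$ is a probability measure on $[\varepsilon/3,2\varepsilon]$ with $\mu(s)\le C\delta/\varepsilon$.

Let $n(z,z')$ count the chords with exactly one end in $(z,z')$, and define
$$\Xi(b)=\frac\delta\varepsilon\sum_s\mu(s)\sum_{z\in\Lambda\cap(b-s,b)}\big(n(z,z+s)-\mathbb En(z,z+s)\big).$$
This statistic is centred and symmetric under reflection about $b$. Only chords with an end within $2\varepsilon$ of $b$ contribute.

A chord of diameter $\ell$ contributes $O(\min(1,\ell/\varepsilon))$ to $\Xi(b)$. The same bound holds for its contribution to
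$$\frac\varepsilon\delta\big(\Xi(b+\delta)-\Xi(b)\big)=\sum_s\mu(s)\big(n(b^+,b^++s)-n(b^+-s,b^+)\big),$$
since short chords around $b^+$ cancel. The argument of Lemma 4, at scale $\varepsilon$, therefore gives
$$\|\Xi(b)\|_p\le C,\qquad\|\Xi(b+\delta)-\Xi(b)\|_p\le C\delta/\varepsilon.\tag{2}$$

We also need that, for every interval $I$ of length $\ell\le1$ and every $p$,
$$\mathbb E\sum_{b\in I:\ \operatorname{diam}\gamma_b>\ell/2}(1+|\Xi(b)|)^p\le C_p.\tag{3}$$
To see this, let $J$ be an interval of length $\varepsilon$. Treat the chords of diameter at most $\varepsilon$ by (2), and the others by Lemma 1. This bounds $\max_J|\Xi|$, and the number of $b\in J$ with $\operatorname{diam}\gamma_b>\varepsilon$, by a variable that has bounded moments and depends only on the hexagons within $10\varepsilon$ of $J$.

For $\ell\le100\varepsilon$, (3) then follows by Cauchy–Schwarz. For larger $\ell$, each of the $O(\ell/\varepsilon)$ intervals $J$ contributes only on an independent event of probability $C\varepsilon/\ell$, by the two-arm bound. This proves (3). By Lemma 1 and Hölder's inequality, the sum in (3) is in fact bounded in every $L^p$.

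In the rest of the paper, $o(1)$ refers to letting first $\delta\to0$ and then $\varepsilon\to0$.

**Proposition 4.** *There are bounded numbers $c_{\delta,\varepsilon}$, independent of $\phi$, such that for all $g\in C^1_c(\mathbb R)$,*
$$\mathbb E\sum_b\Xi(b)\,\Delta(gW)_b=c_{\delta,\varepsilon}\sum_bg(b^+)\,\Delta Z_b+o(1).$$

*Proof.* Fix a continuous bump $g_0\ge0$, and put $F^0_b=g_0(b)\mathbf 1\{\gamma_b\text{ has height}>1\}$. Define
$$c_{\delta,\varepsilon}=\frac{\mathbb E\sum_bF_b^0\,\Xi(b)}{\mathbb E\sum_bF^0_b}.$$
This is bounded, by (3) and RSW.

We shall use the following consequence of Lemma 4(iii). Suppose $U$ is centred, and is unchanged except with probability $C\rho$ when the colours outside $B(x,\rho)$ are resampled. Then
$$|\mathbb E[W_xU]|\le C\rho^\alpha\|U\|_4.\tag{4}$$
Indeed, replace $U$ by its conditional expectation given the colours inside the ball, and $W_x$ by its value after resampling the inside. The two new variables are independent.

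Write $\Delta(gW)_b=g(b^+)\Delta W_b+W_{b^-}\Delta g_b$. By (4) with $\rho=\sqrt\varepsilon$, the second term contributes $O(\varepsilon^\alpha)$. We split the first term according to the height of $\gamma_b$, at a small threshold $r$.

**Low chords.** We claim that chords of height at most $r$ contribute $O(r^\alpha)+o(1)$. The same argument applies with $\Xi$ replaced by $1$. We sort these chords by diameter.

- *Diameter above $\sqrt r$.* By RSW, such a low chord exists near the support of $g$ with probability at most $Ce^{-c/\sqrt r}$. By (3) and Cauchy–Schwarz, the contribution is $O(r)$.

- *Diameter below $\varepsilon^2$.* Pair the two ends of each chord using (1). At scale $\ell$ there are $O(1/\ell)$ intervals, and $|\Delta W_b|\le C\ell W^*$. By (2), the oscillation of $g\Xi$ over a neighbourhood of each interval is $O(\ell/\varepsilon)$ in $L^p$. The total is $\sum_{\ell\le\varepsilon^2}O(\ell/\varepsilon)=O(\varepsilon)$.

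- *Intermediate dyadic scales $\ell$.* Let $I$ have length $\ell$, and let $x\in\Lambda$ be a point at $I$. For $b\in I$,
$$g(b^+)\Delta W_b=\tfrac2{\sqrt3}g(x)\phi'(x)(b'-b)W_x+O\Big(\ell^2W^*+\ell\sup_{|z-x|\le C\ell}|W_z-W_x|\Big).$$
Let $U=\sum_{b\in I}(b'-b)\Xi(b)$, summed over the ends of low chords of scale $\ell$. Each term is centred, by reflection about $b$, and $\|U\|_4\le C\ell$ by (3). Apply (4) with $\rho=C\sqrt{\ell+\varepsilon}$ to the main term, and Lemma 4(iii) to the error. The interval contributes $O(\ell(\ell+\varepsilon)^\alpha)$. Summing over intervals and scales gives $O(r^\alpha+\varepsilon^\alpha\log(1/\varepsilon))$.

**High chords.** Fix $r$, and put $F_b=g(b^+)\Delta W_b\,\mathbf 1\{\gamma_b\text{ has height}>r\}$. It remains to show that
$$\mathbb E\sum_bF_b\big(\Xi(b)-c_{\delta,\varepsilon}\big)=o(1).\tag{5}$$

*Step 1: localization.* Define $\Xi^K(b)$ as follows. Keep only the chords of diameter at most $K\varepsilon$, add the contribution of a chord from $b$ to $\infty$, subtract the same mean as in $\Xi$, and truncate at $\pm K$. This is a bounded function of the configuration within $(K+3)\varepsilon$ of $b$.

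At the end of a high chord, $\Xi^K(b)=\Xi(b)$ unless $|\Xi(b)|>K$ or a second terminal within $2\varepsilon$ of $b$ lies on a chord of diameter greater than $K\varepsilon$. The expected number of such $b$ in a bounded set is $O_r(1/K)$. For the first case use (3). For the second, use the three-arm bound up to scale $K\varepsilon$ and the two-arm bound beyond it. By Hölder's inequality, replacing $\Xi$ by $\Xi^K$ in (5) costs $O_r(K^{-\alpha})$.

*Step 2: resampling a strip.* Let $\sigma'$ be the colouring $\sigma$ resampled below height $y_0$, and put $Y=2y_0^{1/4}$. Choose $L$ so that the supports of $\phi,g,g_0$ lie in $(-L,L)$. With probability tending to $1$ as $y_0\to0$, both colourings have the following properties.

- Chords with an end in $[-L,L]$ have diameter less than $y_0^{-1/4}/2$.
- No half-annulus of radii $3y_0$ and $y_0^{1/4}$, centred at $x\in y_0\mathbb Z$ with $|x|\le y_0^{-1/4}$, is crossed by two pieces of interface. The union bound for failure is $Cy_0^{-5/4}y_0^{3/2}$.

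Follow a relevant chord from its highest edge, above height $Y$, in either direction. It is the same in $\sigma$ and $\sigma'$ until it reaches height $y_0$. In both colourings it then ends within distance $Y$, without returning to height $Y$. This matches the chords of height greater than $Y$ in the two colourings. The matching preserves heights and moves each end $b$ to a point $\tilde b$ at distance at most $2Y$.

Fix $\rho<r$. By Lemma 4(ii) and RSW, the chords of height at most $\rho$ contribute a factor to $W_z$ that tends to $1$ in probability as $\rho\to0$, uniformly in $z$. The number of higher chords is tight. By the three-arm bound, their ends are more than $4Y$ apart with probability tending to $1$ as $y_0\to0$, so the matching preserves their order. With (1) and the moment bounds, this gives
$$\mathbb E\sum_bF_b\,\Xi^K(b)=\mathbb E\sum_{\tilde b}F_{\tilde b}(\sigma')\,\Xi^K(b)+o_{y_0}(1),\tag{6}$$
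where $o_{y_0}(1)\to0$ as $y_0\to0$, uniformly in small $\varepsilon$ and $\delta$. On the right, $b$ is the end reached in $\sigma$ by the interface heading towards $\tilde b$. The term is taken to be $0$ if that interface returns to height $Y$ after reaching height $y_0$.

*Step 3: forgetting.* Condition on $\sigma'$ and fix $\tilde b$. The colours of $\sigma$ below height $y_0$ are still independent. Continue the corresponding interface in $\sigma$ down to height $qy_0$. Unless it returns to height $Y$, its part since its last visit to that height defines a state.

Take $\kappa=K^{-2}$ in Lemma 6. For small $\varepsilon$, the conditional mean of $\Xi^K(b)$ given the state is then $c^K+O(1/K)$, for a number $c^K$ that does not depend on the state. Hence (6) equals
$$c^K\,\mathbb E\sum_bF_b+O_r(1/K)+o_{y_0}(1).$$
The same three steps apply to $F^0$, and show that $c^K-c_{\delta,\varepsilon}=O(K^{-\alpha})+o_{y_0}(1)$.

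Letting $\delta,\varepsilon,y_0,1/K$ tend to zero in this order proves (5). Finally let $r\to0$. ∎

### 8.3 Proof of Theorem 2

Let $\phi$ be small, let $f\in C^2_c$, and put $g=fe^{-\mathcal H\phi}\in C_c^1$. A dot denotes the derivative with respect to $\phi$ in the direction given in brackets.

**The response to an interval.** Take $z<z'$ in $\Lambda$ with $z'-z\le2\varepsilon$, and write $n=n(z,z')$. For the $n$ chords with exactly one end in $(z,z')$, let $D_i$ be the value of $\phi$ at the outer end minus its value at the inner end. These chords have weights $t(D_i)$ in $W_z$ and $t(-D_i)$ in $W_{z'}$, and all other weights agree. Since $t'=-t/\sqrt3-\frac43\sin$,
$$\dot W_z[\mathbf 1_{(z,z')}]=W_z\Big(\frac n{\sqrt3}+\frac43\sum_i\frac{\sin D_i}{t(D_i)}\Big),\qquad \dot W_{z'}[\mathbf 1_{(z,z')}]=W_{z'}\Big(-\frac n{\sqrt3}+\frac43\sum_i\frac{\sin D_i}{t(-D_i)}\Big).$$
We have $t(-D)-t(D)=\frac2{\sqrt3}\sin D$. So the second term in each formula equals $\frac2{\sqrt3}(W_{z'}-W_z)$, up to an error
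$$O\Big(W^*e^{CS}\sum_{i\ne j}|D_iD_j|\Big),\qquad S=\sum_i|D_i|.$$

This error has expectation $O(\varepsilon^{1+\alpha})$. Indeed, $S$ has all exponential moments bounded, by the proof of Lemma 4. With probability $1-O(\varepsilon^{3/2})$, at most one of the chords has diameter greater than $\varepsilon^{1/4}$. In that case $\sum_{i\ne j}|D_iD_j|\le2SS'$, where $S'$ is the part of $S$ coming from the smaller chords. Summing over scales gives $\|S'\|_p\le C\varepsilon^{1/4}$ for all $p$. With the two-arm bound it gives $\|S\|_p\le C\varepsilon^{0.9}$ for $p$ close to $1$. Hölder's inequality completes the estimate. Therefore
$$\begin{aligned}g(z)\dot Z(z)[\mathbf 1_{(z,z')}]+g(z')\dot Z(z')[\mathbf 1_{(z,z')}]={}&-\tfrac1{\sqrt3}\,\mathbb E\big[n\,(g(z')W_{z'}-g(z)W_z)\big]\\&+\tfrac2{\sqrt3}(g(z)+g(z'))(Z(z')-Z(z))+O(\varepsilon^{1+\alpha}).\end{aligned}$$

**Averaging.** Put $z'=z+s$, multiply by $\mu(s)\delta/\varepsilon$, and sum over $s$ and $z$. We may centre $n$, because $\mathbb En$ does not depend on $z$ and the sum of $g(z')W_{z'}-g(z)W_z$ over $z$ vanishes. The first term on the right becomes $-\frac1{\sqrt3}\mathbb E\sum_b\Xi(b)\Delta(gW)_b$.

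Apply Proposition 4, sum by parts, and use Proposition 3. With $A=\int\psi$, we obtain
$$\frac\delta\varepsilon\sum_zg(z)\dot Z(z)[\psi_z]=-\frac{2A-c_{\delta,\varepsilon}}{\sqrt3}\,Z(\infty)\int g'e^{\mathcal H\phi}+o(1)=\frac{2A-c_{\delta,\varepsilon}}{\sqrt3\,\pi}\,\mathcal E(f,\phi)\,Z(\infty)+o(1).$$

Since $\psi$ is even, $\mathcal H\psi_z(z)=0$. Differentiating Proposition 3 therefore gives $g(z)\dot Z(z)[\psi_z]=f(z)\dot Z(\infty)[\psi_z]$, up to an error that tends to $0$ with $\delta$. For fixed $\varepsilon$ this error is uniform in $z\in\operatorname{supp}f$, because the $\psi_z$ form a precompact family in $C^1$.

The function $\frac\delta\varepsilon\sum_zf(z)\psi_z$ tends to $Af$ in $C^1$. By Lemma 4(i) and Cauchy's estimate, the left-hand side above is thus $A\dot Z(\infty)[f]+o(1)$.

Now take any sequence $\delta\to0$. Extract a subsequence along which $c_{\delta,1/k}$ converges for each $k$, and take a limit point of these limits. We get a constant $c_*$, independent of $\phi$ and $f$, such that along the subsequence
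$$\dot Z_\delta(\infty)[f]-2c_*\,\mathcal E(f,\phi)\,Z_\delta(\infty)\to0 .$$
Apply this at $\theta\phi$ with $f=\phi$, and integrate over $\theta\in[0,1]$ by dominated convergence. This yields
$$Z^\phi_\delta(\infty)\to e^{c_*\mathcal E(\phi,\phi)}\tag{7}$$
for small $\phi$. By Vitali's theorem, (7) holds for all real $\phi\in C_c^2$.

**The constant.** Let $\chi_R$ rise from $0$ to $\pi/3$ on $[-1,1]$, with $\chi_R(0)=\pi/6$, stay constant up to $R-1$, and fall back to $0$ on $[R-1,R+1]$. The two ramps are smooth, monotone and of fixed shape.

Take $z=\delta/2$. Every $D_\gamma$ then lies in $[-\pi/3,\pi/6+O(\delta)]$, so the weights are bounded above and away from zero. A chord with no end on the ramps has weight $t(0)=1$ or $t(-\pi/3)=1$. The proof of Lemma 4 thus involves only intervals near the two ramps, and it bounds the exponential moments of $|\log W_z|$ uniformly in $R$. Hence $\log Z_\delta^{\chi_R}(z)=O(1)$.

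By (7) and Proposition 3, on the other hand, this logarithm converges to
$$c_*\mathcal E(\chi_R,\chi_R)+\mathcal H\chi_R(0)=\Big(-\frac{2\pi^2}9c_*+\frac13\Big)\log R+O(1).$$
Therefore $c_*=3/(2\pi^2)$ for every subsequence. This proves the first limit in Theorem 2, and Proposition 3 gives the second. ∎
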